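\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}

\title{Sharp Conformal Upper Bounds for the First Min--Max Width\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the analogue of Hersch's inequality for the first Almgren--Pitts width in all sufficiently high dimensions. Among conformal metrics of a given volume on the sphere, the round metrics are the only maximizers of the width. No curvature assumption is made. The same constant is the optimal upper bound for the first free-boundary width of any spherical domain with any conformal metric.

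For an arbitrary compact manifold, with or without boundary, we bound the first width by the Li--Yau conformal volume, with a constant that is asymptotically sharp as the dimension grows. As applications, we obtain minimal hypersurfaces with explicit area bounds, and we show that a high-dimensional round sphere is determined by its volume spectrum among closed, simply connected, locally conformally flat manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Main Result}

The first nonzero eigenvalue of the Laplacian is the simplest min--max value attached to a Riemannian manifold. By a theorem of Hersch \cite{Her}, extended to higher dimensions by El Soufi and Ilias \cite{EI}, every metric $g$ on $S^d$ conformal to the round one satisfies
\[
\lambda_1(S^d,g)\,\Vol(S^d,g)^{2/d}\le d\,|S^d|^{2/d},
\]
with equality only for round metrics.

For the area functional, the role of $\lambda_1$ is played by the first width $\omega_1(N,g)$. It is the infimum, over all sweepouts of $N$ by hypersurfaces, of the area of the largest slice. When $\partial N\ne\emptyset$, the slices have free boundary. Min--max theory realizes this number by a minimal hypersurface, and local variational theory describes that hypersurface: Jiao, Zhao and Zhu \cite{JZZ} recently showed that the first free-boundary width of a generic metric in dimensions three to seven has a realization of Morse index one. Such local results do not say how large the hypersurface is. The basic global question, raised by Ambrozio and Montezuma \cite{AM} for three-spheres, is the following.

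\begin{question}\label{q1}
How large can the width be among metrics of a given volume in a conformal class? In particular, does the round sphere maximize the width in its conformal class?
\end{question}

The difficulty is that Hersch's argument bounds an integral. For the width, it controls only the \emph{average} area of the slices of a sweepout, whereas one must control the \emph{largest} slice. The distinction is real: on $S^2$ the round metric is not the maximizer.

Our first main result shows that it is the maximizer in all sufficiently high dimensions. We write $d$ for the ambient dimension.

\begin{theorem}[Theorem \ref{thm:Aprecise}]\label{thm:A}
There is an integer $d_0$ such that the following holds for every $d\ge d_0$. Let $(N^d,g)$ be a compact connected Riemannian manifold, with possibly empty boundary, which embeds conformally in $S^d$. Then
\begin{equation}\label{eq:hersch}
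\omega_1(N,g)\le |S^{d-1}|\left(\frac{\Vol(N,g)}{|S^d|}\right)^{\frac{d-1}{d}} .
\end{equation}
Equality holds if and only if $(N,g)$ is a round sphere.
\end{theorem}

The hypothesis is satisfied by every conformal metric on $S^d$, and by every conformal metric on a smooth compact domain of Euclidean space, hyperbolic space or the sphere. The constant is optimal in each of these conformal classes (Corollary \ref{cor:sup}).

For general conformal classes, Li and Yau \cite{LY} bounded $\lambda_1$ by the conformal volume
\[
V_c(N,[g]):=\inf_{\Phi}\ \sup_{T}\ \Vol\bigl(N,(T\circ\Phi)^*g_{S^q}\bigr).
\]
Here $\Phi$ runs over the conformal immersions of $N$ into spheres $S^q$, and $T$ over the M\"obius transformations of $S^q$. This suggests a second question.

\begin{question}\label{q2}
Does the conformal volume control the first width, with the constant dictated by the round sphere?
\end{question}

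Our second main result says that it does, up to a factor tending to one.

\begin{theorem}[Theorem \ref{thm:Bprecise}]\label{thm:B}
There is an absolute constant $C$ such that every compact connected Riemannian manifold $(N^d,g)$ with $d\ge d_0$, with or without boundary, satisfies
\[
\omega_1(N,g)\le \bigl(1+Cd^{-1/4}\bigr)\,\frac{|S^{d-1}|}{|S^d|}\,V_c(N,[g])^{\frac1d}\,\Vol(N,g)^{\frac{d-1}{d}} .
\]
\end{theorem}

We record two applications to min--max theory.

\begin{theorem}[Theorems \ref{thm:existence} and \ref{thm:rigidity}]
Let $(N^d,g)$ be as in Theorem \ref{thm:A}.
\begin{enumerate}
\item $N$ contains a free-boundary minimal hypersurface, closed if $\partial N=\emptyset$ and smooth outside a set of codimension seven, whose area is at most that of an equator in the round sphere of the same volume.
\item If $(N,g)$ has the volume spectrum of the unit sphere, then it is isometric to the unit sphere.
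\end{enumerate}
\end{theorem}

The threshold $d_0$ is effective but large, and we have not computed it. We do not prove \eqref{eq:hersch} for $3\le d<d_0$. Proposition \ref{prop:local} proves it near the round metric for every $d\ge4$.

\subsection{Related Works and Motivation from Min--Max Theory}

The widths $\omega_k$ form Gromov's nonlinear analogue of the Laplace spectrum \cite{Gro}. They satisfy a Weyl law \cite{LMN}, and they produce minimal hypersurfaces in closed manifolds \cite{Pit,SS,MN} and in manifolds with boundary \cite{LZ,BLPS}.

The closest earlier work is that of Ambrozio and Montezuma \cite{AM}. Using the Yamabe flow, they proved \eqref{eq:hersch} for the Simon--Smith width of conformal metrics on $S^3$ with positive Ricci curvature. They also showed that the normalized width is unbounded when the conformal class varies. In dimension two, $\omega_1$ is a sum of lengths of closed geodesics \cite{CM}, so smoothings of the Calabi--Croke sphere \cite{Cro} violate \eqref{eq:hersch}. Bounds with non-sharp dimensional constants are due to Guth \cite{Gut} for Euclidean domains and to Glynn-Adey and Liokumovich \cite{GL} for conformal classes; see also Sabourau \cite{Sab}. To our knowledge, \eqref{eq:hersch} was not known for the whole conformal class in any dimension $d\ge3$. On the inverse problem, Ambrozio, Marques and Neves \cite{AMN} proved that the round projective plane is determined by its volume spectrum.

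Several ingredients of our proof are classical. M\"obius balancing comes from \cite{Her,LY}. The Fourier estimate for the largest hyperplane section goes back to Falconer \cite{Fal} and Oberlin--Stein \cite{OS}, and its use for widths is explained in \cite{Gut}. Bounding a width by cutting a manifold along a small hypersurface is the method of Balacheff--Sabourau \cite{BS} and of \cite{GL,Sab}. The passage from isoperimetry to concentration follows Gromov--Milman \cite{GM}. The principle that most one-dimensional projections of a high-dimensional measure look alike is due to Sudakov \cite{Sud} and Diaconis--Freedman \cite{DF}.

\subsection{Idea of Proofs}

The natural test sweepouts are the families of parallel hyperspheres $\{x\cdot u=t\}$. On their own they do not suffice. If the metric has three very long cylindrical spikes, then every such family cuts one of the spikes lengthwise, in any M\"obius frame.

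We therefore pass first to a minimal counterexample. We define the width of an arbitrary compact subset of $N$. If the inequality fails, we choose a compact set that is minimal among those violating it by a fixed amount. Such a set cannot be cut cheaply, so it satisfies a linear isoperimetric inequality with constant of order $\sqrt d$. This reduction loses nothing in the constant of the theorem.

After M\"obius balancing, the isoperimetric inequality forces the volume to concentrate within distance $O(d^{-1/2})$ of \emph{every} equator, and to decay in small balls. In particular, there are no spikes. Two random points are then almost orthogonal, so for a random direction $u$ the area of the slices is controlled by a Gaussian profile. This proves Theorem \ref{thm:B}.

For Theorem \ref{thm:A} the error must be removed. With suitable normalization, the average area of an equator is $1-\delta$, where $\delta\ge0$ is the deficit in H\"older's inequality. We show that replacing each equator by the largest parallel slice adds at most $Cd^{-1/4}\delta$ on average. Spherical harmonics of degree one are small by balancing. Those of degree two do not move the maximum unless they are large. The remaining ones are small by concentration. The region where the conformal factor is very large is treated by a separate local estimate.

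\subsection{Organization of the Paper}

Section \ref{sec:prelim} defines widths of compact sets and estimates sweepouts by hyperspheres. Section \ref{sec:tight} constructs the minimal counterexample and proves that its volume concentrates. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:A} and \ref{sec:B}. Section \ref{sec:app} contains the optimality statement, the local result and the applications.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(N^d,g)$ is a smooth compact connected Riemannian manifold with possibly empty boundary, and $|K|$ denotes the $g$-volume of $K\subset N$. The letters $c,C$ denote positive \emph{absolute} constants; in particular they do not depend on $d$. Except in Proposition \ref{prop:local}, we assume $d\ge d_0$, where $d_0$ is a large absolute constant. We put
\[
\gamma_d:=\frac{|S^{d-1}|}{|S^d|},\qquad\text{so that}\qquad \frac{\sqrt d}{3}\le\sqrt{\frac{d-1}{2\pi}}\le\gamma_d\le\sqrt{\frac d{2\pi}} .
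\]

\subsection{Widths of Compact Sets}

For a set $E\subset N$ of finite perimeter, let $\partial^*E$ be its reduced boundary in the interior of $N$, and put $P(E;U):=\cH^{d-1}_g(\partial^*E\cap U)$. An \emph{admissible path} is an $L^1$-continuous family $\{E_s\}_{s\in[0,1]}$ of such sets with $E_0=\emptyset$ and $E_1=N$, and with no concentration of mass:
\[
\lim_{r\to0}\ \sup_{s\in[0,1],\,p\in N}P(E_s;B^g_r(p))=0 .
\]
For instance, the sublevel sets of a Morse function form an admissible path. For a compact set $K\subset N$, define
\[
W(K):=\inf_{U}\ \inf_{\{E_s\}}\ \sup_{s}P(E_s;U),
\]
where $U$ runs over the relatively open neighborhoods of $K$ in $N$, and $\{E_s\}$ over the admissible paths.

The boundaries of an admissible path form a one-sweepout by relative $\mathbb Z_2$-cycles in the sense of \cite{LMN,JZZ}. Hence
\begin{equation}\label{eq:omegaW}
\omega_1(N,g)\le W(N).
\end{equation}
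All our upper bounds will be proved for $W$. In the other direction, every one-sweepout contains a loop that lifts to a path from a set to its complement. It therefore has a slice bounding half of the volume. The spherical isoperimetric inequality and the sweepout by latitudes then give $\omega_1(S^d)=W(S^d)=|S^{d-1}|$ for the unit sphere.

\subsection{Conformal Immersions}

Fix a conformal immersion $\Phi:N\to S^q\subset\R^{q+1}$ and a finite number $\cV$ such that
\begin{equation}\label{eq:V}
\Vol\bigl(N,(T\circ\Phi)^*g_{S^q}\bigr)\le\cV\qquad\text{for every M\"obius transformation }T .
\end{equation}
Write
\[
g_0:=\Phi^*g_{S^q},\qquad g=\rho^2g_0,\qquad d\sigma:=\cV^{-1}d\!\Vol_{g_0}.
\]
Thus $\sigma(N)\le1$. In expressions such as $x\cdot u$ and $|x-y|$, a point of $N$ stands for its image under $\Phi$. For a bounded Borel function $f$ on $N$ and $0<a\le5$, set
\[
I_a(f):=\iint\frac{f(x)f(y)}{|x-y|^a}\,d\sigma(x)\,d\sigma(y).
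\]
The next lemma shows that this integral converges absolutely.

\begin{lemma}\label{lem:potential}
For $x\in S^q$ and $r>0$ we have $\sigma\{y:|y-x|<r\}\le(4r)^d$. Consequently, if $0\le f\le L^d$, $\int f\,d\sigma\le M$ and $0<a\le5$, then
\[
\int\frac{f(y)}{|x-y|^a}\,d\sigma(y)\le CL^aM^{1-a/d}.
\]
\end{lemma}

\begin{proof}
For the first claim we may assume $r<1$. Put $p=(1-r)x$. There is a M\"obius transformation with conformal factor $(1-|p|^2)/|y-p|^2$, and this factor is at least $1/(4r)$ when $|y-x|<r$. Now apply \eqref{eq:V}. For the second claim, the integral is at most
\[
a\int_0^\infty r^{-a-1}\min\{M,(4Lr)^d\}\,dr=\frac d{d-a}(4L)^aM^{1-a/d}. \qedhere
\]
\end{proof}

\subsection{Sweepouts by Hyperspheres}

Let $f\ge0$ be a bounded Borel function. For $\xi\in\R^{q+1}\setminus\{0\}$ define
\[
A_f(\xi,t):=\frac1{\cV}\int_{\{x\cdot\xi=t\}}f\,d\cH^{d-1}_{g_0},
\qquad
\cM(f):=\frac1{\gamma_d}\,\E\,\|A_f(\xi,\cdot)\|_{L^\infty(\R)} .
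\]
The $L^\infty$ norm depends only on the direction of $\xi$. We may therefore take $\xi$ either to be a standard Gaussian vector or to be uniform on $S^q$. The functional $\cM$ is subadditive.

\begin{lemma}\label{lem:fourier}
Let $f\ge0$ be bounded. For a suitable $C$, set
\[
\Psi_f(s):=\iint f(x)f(y)\Bigl(e^{-s^2|x-y|^2/2}+Cd^{-1/2}e^{-s^2|x-y|^2/4}\Bigr)d\sigma(x)\,d\sigma(y).
\]
Then
\begin{equation}\label{eq:fourier}
\cM(f)\le\frac{1+C/d}{\sqrt{2\pi}}\int_\R\Psi_f(s)^{1/2}ds\le C\bigl(I_1(f)I_3(f)\bigr)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\xi$ Gaussian, and let $\xi_x$ be its orthogonal projection to $d\Phi(T_xN)$. By the coarea formula, $A_f(\xi,\cdot)$ is the density of the push-forward of $|\xi_x|f\,d\sigma$ under $x\mapsto x\cdot\xi$. We have $|\xi_x|\le\sqrt d\,w_x(\xi)$, where $w_x$ is the polynomial
\[
w_x(\xi):=\tfrac12\bigl(1+|\xi_x|^2/d\bigr).
\]
Hence Fourier inversion gives
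\[
\|A_f(\xi,\cdot)\|_\infty\le\frac{\sqrt d}{2\pi}\int_\R|\varphi(\xi,s)|\,ds,
\qquad
\varphi(\xi,s):=\int w_x(\xi)f(x)e^{-is\,x\cdot\xi}d\sigma(x).
\]
With $\zeta=s(x-y)$, the Gaussian shift formula reads
\[
\E\bigl[w_x(\xi)w_y(\xi)e^{-i\zeta\cdot\xi}\bigr]=e^{-|\zeta|^2/2}\,\E\bigl[w_x(\xi-i\zeta)w_y(\xi-i\zeta)\bigr].
\]
The random variable
\[
w_x(\xi-i\zeta)-1=\frac1{2d}\bigl(|\xi_x|^2-d-2i\,\xi_x\cdot\zeta_x-|\zeta_x|^2\bigr)
\]
has $L^2$ norm at most $Cd^{-1/2}(1+|\zeta|^2)$. So the expectation on the left of the shift formula differs from $e^{-|\zeta|^2/2}$ by at most $Cd^{-1/2}e^{-|\zeta|^2/4}$. It follows that $\E|\varphi(\xi,s)|^2\le\Psi_f(s)$, which proves the first inequality.

Integrating in $s$ gives $\int\Psi_f\le CI_1(f)$ and $\int s^2\Psi_f\le CI_3(f)$. By Cauchy--Schwarz,
\[
\Bigl(\int\Psi_f^{1/2}\Bigr)^2\le\pi\int(\lambda+s^2/\lambda)\Psi_f\qquad\text{for every }\lambda>0 .
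\]
Optimizing in $\lambda$ proves the second inequality.
\end{proof}

\begin{lemma}\label{lem:linear}
Every compact set $K\subset N$ satisfies $W(K)\le\gamma_d\cV\,\cM(\rho^{d-1}\one_K)$. In particular, $W(K)=0$ if $|K|=0$.
\end{lemma}

\begin{proof}
Let $U\supset K$ be open. By Sard's theorem, $x\cdot\xi$ is a Morse function for almost every $\xi$, so its sublevel sets form an admissible path. Their perimeter in $U$ is lower semicontinuous in the level $t$, and equals $\cV A_{\rho^{d-1}\one_U}(\xi,t)$ for almost every $t$. Its supremum is therefore its essential supremum. Averaging over $\xi$, we obtain
\[
\frac{W(K)}{\gamma_d\cV}\le\cM(\rho^{d-1}\one_U)\le\cM(\rho^{d-1}\one_K)+\cM(\rho^{d-1}\one_{U\setminus K}).
\]
As $U$ decreases to $K$, the last term tends to zero by \eqref{eq:fourier} and dominated convergence.
\end{proof}

\section{Construction of Tight Sets}\label{sec:tight}

\subsection{Reduction to Tight Sets}

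A \emph{cut} is the preimage $S\subset N$ of a round hypersphere of $S^q$ to which $\Phi$ is transverse. Given a cut and a compact set $K$, let $K^-$ and $K^+$ be the intersections of $K$ with the preimages of the two closed caps bounded by the hypersphere.

\begin{lemma}\label{lem:cut}
For every cut $S$ and every compact set $K$,
\[
W(K)\le\max\{W(K^-),W(K^+)\}+\cH^{d-1}_g(K\cap S).
\]
\end{lemma}

\begin{proof}
Let $D^\pm$ be the preimages of the two open caps, and fix $\varepsilon>0$. Choose open sets $U^\pm\supset K^\pm$ and admissible paths $E^\pm_s$ with $P(E^\pm_s;U^\pm)\le W(K^\pm)+\varepsilon$. Choose an open set $U^0\supset K\cap S$ with $\cH_g^{d-1}(S\cap U^0)\le\cH_g^{d-1}(K\cap S)+\varepsilon$. The closed set
\[
\bigl((D^-\cup S)\setminus U^-\bigr)\cup\bigl((D^+\cup S)\setminus U^+\bigr)\cup(S\setminus U^0)
\]
is disjoint from $K$. Let $U$ be its complement.

Follow the path $E^-_s\cap D^-$ from $\emptyset$ to $D^-$, and then the path $D^-\cup E^+_s$ from $D^-$ to $N$. Up to null sets, each reduced boundary lies in one of the sets $(\partial^*E_s^\pm\cap D^\pm)\cup S$. The concatenated path is thus admissible, and its perimeter in $U$ is at most $\max_\pm W(K^\pm)+\cH_g^{d-1}(K\cap S)+2\varepsilon$.
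\end{proof}

\begin{definition}
A compact set $K\subset N$ is \emph{tight} if $|K|>0$ and every cut $S$ satisfies
\begin{equation}\label{eq:tight}
\cH^{d-1}_g(K\cap S)\ge\frac{\gamma_d}2\Bigl(\frac{\cV}{|K|}\Bigr)^{1/d}\min\{|K^-|,|K^+|\}.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:reduction}
Let $\Theta\ge\gamma_d\cV^{1/d}$, and suppose that
\begin{equation}\label{eq:goal}
W(K)\le\Theta\,|K|^{1-1/d}
\end{equation}
for every tight set $K$. Then \eqref{eq:goal} holds for every compact set. Moreover, a compact set of positive volume that attains equality is tight.
\end{proposition}

\begin{proof}
We start with an observation. Let $|K|>0$ and $\eta\ge0$. Suppose that $W(K)\ge\Theta|K|^{1-1/d}+\eta$, while $W(K')\le\Theta|K'|^{1-1/d}+\eta$ for every proper compact subset $K'$ of $K$. We claim that $K$ is tight.

Let $S$ be a cut and put $v=\min_\pm|K^\pm|$. We may assume $v>0$. Then both $K^\pm$ are proper subsets of $K$ of volume at most $|K|-v$. Lemma \ref{lem:cut} and concavity give
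\[
\cH_g^{d-1}(K\cap S)\ge\Theta\bigl(|K|^{1-1/d}-(|K|-v)^{1-1/d}\bigr)\ge\frac{d-1}d\,\Theta\,|K|^{-1/d}v .
\]
This implies \eqref{eq:tight} and proves the claim.

Now suppose that \eqref{eq:goal} fails for some compact set. Then for some $\eta>0$ the family
\[
\mathcal K:=\bigl\{K\subset N\text{ compact}:\ W(K)\ge\Theta|K|^{1-1/d}+\eta\bigr\}
\]
is nonempty. Let $\{K_\alpha\}$ be a chain in $\mathcal K$ with intersection $K_\infty$. By compactness, every open neighborhood of $K_\infty$ contains some $K_\alpha$. Hence
\[
W(K_\infty)\ge\inf_\alpha W(K_\alpha)\ge\Theta|K_\infty|^{1-1/d}+\eta .
\]
By Zorn's lemma, $\mathcal K$ has a minimal element $K$. Since $W(K)\ge\eta$, Lemma \ref{lem:linear} shows that $|K|>0$. By the observation $K$ is tight, which contradicts the hypothesis.

The last assertion is the observation with $\eta=0$.
\end{proof}

\subsection{Concentration of Volume}\label{sec:concentration}

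For the rest of this section, $K$ is a tight set. Tightness, \eqref{eq:V} and \eqref{eq:goal} are unchanged if we rescale $g$ or compose $\Phi$ with a M\"obius transformation. The push-forward under $\Phi$ of the volume measure of $K$ has no atoms. By the balancing lemma \cite{Her,LY}, some M\"obius transformation moves its barycenter to the origin. We may therefore assume
\begin{equation}\label{eq:normal}
|K|=\cV,\qquad \int x\,d\mu(x)=0,\qquad\text{where }d\mu:=\rho^d\one_K\,d\sigma .
\end{equation}
Then $\mu$ is a probability measure. Put $F:=\rho^{d-1}\one_K$. Lemma \ref{lem:linear} becomes
\begin{equation}\label{eq:WM}
W(K)\le\cM(F)\cdot\gamma_d\cV^{1/d}|K|^{1-1/d},
\end{equation}
so our task is to bound $\cM(F)$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\int_AF\,d\sigma\le\mu(A)^{1-1/d}\sigma(A)^{1/d}\qquad\text{for every Borel set }A.
\end{equation}

\begin{lemma}\label{lem:concentration}
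For every $u\in S^q$, every $t\ge0$ and every integer $j\ge0$,
\begin{align}
\mu\{|x\cdot u|>t\}&\le Ce^{-c\sqrt d\,t},\label{eq:tail}\\
\mu\{|x-u|<2^{-j}\}&\le Ce^{-c\sqrt d}(1+j)^{-50}.\label{eq:balls}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi$ be either $x\cdot u$ or $-|x-u|$, and put $v(t)=\mu\{\psi>t\}$. Almost every nonempty level set of $\psi$ is a cut, and $|\nabla\psi|_g\le1/\rho$. Suppose that $v(t)\le\frac12$. Integrate \eqref{eq:tight} over the levels in $(t,t+\ell)$, and use the coarea formula and \eqref{eq:holder}. This gives
\begin{equation}\label{eq:step}
\frac{\sqrt d}6\,\ell\,v(t+\ell)\le\int_{\{t<\psi\le t+\ell\}}F\,d\sigma\le\bigl(v(t)-v(t+\ell)\bigr)^{1-1/d}\,\sigma\{\psi>t\}^{1/d}.
\end{equation}

First take $\psi=x\cdot u$, let $t_0$ be a median of $\psi$, and put $\ell=24/\sqrt d$. Then $v(t+\ell)\le\frac14v(t)^{1-1/d}$ for $t\ge t_0$. By induction, $v(t_0+j\ell)\le2^{-j}$ for $0\le j\le d$. For $j>d$ the left side vanishes, since $|\psi|\le1$. Applying the same argument to $-u$, we get
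\[
\mu\{|x\cdot u-t_0|>t\}\le Ce^{-c\sqrt d\,t}.
\]
The function $x\cdot u$ has mean zero by \eqref{eq:normal}. Hence $|t_0|\le C/\sqrt d$, and \eqref{eq:tail} follows.

Next take $\psi=-|x-u|$, and let $v_j$ be the left side of \eqref{eq:balls}. By \eqref{eq:tail},
\[
v_j\le v_0=\mu\{x\cdot u>\tfrac12\}\le Ce^{-c\sqrt d}\le\tfrac12 .
\]
Apply \eqref{eq:step} with $t=-2^{-j}$ and $\ell=2^{-j-1}$. By Lemma \ref{lem:potential},
\[
v_{j+1}\le\frac{48}{\sqrt d}(v_j-v_{j+1})^{1-1/d}.
\]
Put $\alpha=1/100$. Since $d$ is large, the last inequality implies $v_j\ge v_{j+1}(1+v_{j+1}^\alpha)$. As long as $v_{j+1}>0$, we deduce
\[
v_{j+1}^{-\alpha}-v_j^{-\alpha}\ge v_{j+1}^{-\alpha}\bigl(1-(1+v_{j+1}^\alpha)^{-\alpha}\bigr)\ge\frac\alpha4 .
\]
Thus $v_j\le C(1+j)^{-100}$. The geometric mean of our two bounds for $v_j$ gives \eqref{eq:balls}.
\end{proof}

\subsection{Splitting the Conformal Factor}\label{sec:split}

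Let $J$ be the integer with $d\le2^J<2d$. Write
\[
F=f+\sum_{j\ge J}f_j,\qquad f:=F\one_{\{\rho\le2^J\}},\qquad f_j:=F\one_{\{2^j<\rho\le2^{j+1}\}},
\]
and put $m:=\mu\{\rho>2^J\}$. The sum is finite because $\rho$ is bounded. From now on, $f$ always denotes this low part of $F$.

\begin{lemma}\label{lem:moments}
For every $x\in S^q$ and $k\in\{0,1,2,3\}$,
\begin{equation}\label{eq:moments}
\int\frac{|x\cdot y|^k}{(1-x\cdot y)^{5/2}}\,f(y)\,d\sigma(y)\le Cd^{-k/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:holder} and \eqref{eq:tail}, the measure $f\,d\sigma$ gives mass at most $Ce^{-c\sqrt d\,t}$ to $\{|x\cdot y|>t\}$. So the region $\{x\cdot y\le\frac12\}$ contributes at most $Cd^{-k/2}$. The remaining region has mass at most $Ce^{-c\sqrt d}$. Since $f\le(2d)^d$ and $2(1-x\cdot y)=|x-y|^2$, Lemma \ref{lem:potential} bounds its contribution by $Cd^5e^{-c\sqrt d}$.
\end{proof}

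\begin{lemma}\label{lem:high}
There are numbers $\varepsilon_j\ge0$ such that
\[
I_1(f_j)\le2^{-j}\varepsilon_j^2,\qquad I_3(f_j)\le2^j\varepsilon_j^2,\qquad\sum_{j\ge J}\varepsilon_j\le Cd^{-1/4}m^{9/10}.
\]
\end{lemma}

\begin{proof}
Let $\mu_j$ be the restriction of $\mu$ to $\{2^j<\rho\le2^{j+1}\}$. It has mass at most $m$ and density at most $2^{(j+1)d}$ with respect to $\sigma$. Also $f_j\,d\sigma\le2^{-j}d\mu_j$.

Fix $x$ and $a\in\{1,3\}$. Let $B=\{y:|x-y|<2^{-\lfloor j/2\rfloor}\}$. By Lemma \ref{lem:potential} and \eqref{eq:balls},
\[
\int_B\frac{d\mu_j(y)}{|x-y|^a}\le C2^{ja}\mu_j(B)^{9/10}\le C2^{ja}m^{4/5}\mu(B)^{1/10}\le C2^{ja}m^{4/5}e^{-c\sqrt d}j^{-5}.
\]
The integral over the complement of $B$ is at most $2^{ja/2}m\le2^{ja}2^{-j/2}m$. Therefore $I_a(f_j)\le2^{j(a-2)}\varepsilon_j^2$ with
\[
\varepsilon_j:=Cm^{9/10}\bigl(e^{-c\sqrt d}j^{-5/2}+2^{-j/4}\bigr).
\]
Summing over $j\ge J$ completes the proof.
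\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

By \eqref{eq:omegaW} and the value of $\omega_1(S^d)$, Theorem \ref{thm:A} is a consequence of the following statement.

\begin{theorem}\label{thm:Aprecise}
Let $d\ge d_0$, and let $\Phi:(N^d,g)\to S^d$ be a conformal embedding. Then every compact set $K\subset N$ satisfies
\[
W(K)\le|S^{d-1}|\left(\frac{|K|}{|S^d|}\right)^{1-1/d}.
\]
If $|K|>0$ and equality holds, then $K=N$ and $(N,g)$ is a round sphere.
\end{theorem}

In this section $q=d$ and $\cV=|S^d|$. Let $K$ be tight and normalized by \eqref{eq:normal}. We identify $N$ with its image, let $\sigma$ be the uniform probability measure on all of $S^d$, and extend $F$, $f$ and $f_j$ by zero. Expectations are taken over a uniformly distributed $u\in S^d$. The main task is to prove that
\begin{equation}\label{eq:main}
\cM(F)\le1-\frac\delta2,\qquad\text{where }\delta:=1-\int F\,d\sigma\in[0,1].
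\end{equation}

\subsection{Section Functions}

For a bounded Borel function $h$ on $S^d$, let $p_h(u,\cdot)$ be the density of the push-forward of $h\,d\sigma$ under $x\mapsto x\cdot u$. Define
\[
G_h(\tau)=G_h(u,\tau):=\gamma_d^{-1}p_h\bigl(u,\tau/\sqrt d\bigr).
\]
For $h\equiv1$ this is
\[
G_1(\tau)=(1-\tau^2/d)_+^{(d-2)/2}\le e^{-\tau^2/4}.
\]
The first four derivatives of $G_1$ are bounded by $Ce^{-\tau^2/8}$. The coarea formula gives $A_F(u,t)=\sqrt{1-t^2}\,p_F(u,t)$, and so
\begin{equation}\label{eq:MG}
\cM(F)\le\E\|G_F\|_\infty .
\end{equation}

\begin{lemma}\label{lem:G}
Let $h$ be bounded. For almost every $u$ we have $G_h\in H^2(\R)$, and $\E\,G_h(0)=\int h\,d\sigma$. Moreover:
\begin{enumerate}
\item For $k=0,1,2$, the form $I_{2k+1}$ is positive semidefinite, and $\E\|G_h^{(k)}\|_{L^2(\R)}^2\le CI_{2k+1}(h)$.
\item If $h\ge0$, then $\E|G_h^{(k)}(\tau)|^2\le CI_{2k+1}(h)$ for $k=0,1$ and every $\tau$.
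\end{enumerate}
\end{lemma}

\begin{proof}
The random variable $(x-y)\cdot u$ has the law of $|x-y|u_1$. Hence
\[
\E\int_\R G_h(\tau)G_h(\tau+\ell)\,d\tau=\frac{\sqrt d}{\gamma_d}\iint\frac{h(x)h(y)}{|x-y|}\,G_1\Bigl(\frac\ell{|x-y|}\Bigr)d\sigma(x)\,d\sigma(y).
\]
The right side is $C^4$ in $\ell$. The Fourier transform of the left side is the nonnegative function $\E|\widehat{G_h}|^2$, which therefore has finite moments up to order four. By Plancherel's theorem,
\[
\E\|G_h^{(k)}\|_{L^2}^2=\frac{\sqrt d}{\gamma_d}\,|G_1^{(2k)}(0)|\,I_{2k+1}(h),\qquad k=0,1,2 .
\]
This proves the regularity and (1). Fubini's theorem gives $\E\,G_h=(\int h\,d\sigma)G_1$, and we may evaluate at $0$ by continuity.

For (2), put $z=x\cdot y$. The first two coordinates of $u$ have joint density $\frac{d-1}{2\pi}(1-|w|^2)_+^{(d-3)/2}$. It follows that
\[
\E\,G_h(\tau)G_h(\tau')=\frac{d-1}{2\pi\gamma_d^2}\iint\frac{h(x)h(y)}{\sqrt{1-z^2}}\,
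\chi\Bigl(\frac{\tau+\tau'}{\sqrt{2(1+z)}},\frac{\tau-\tau'}{\sqrt{2(1-z)}}\Bigr)d\sigma(x)\,d\sigma(y),
\]
where $\chi(w)=(1-|w|^2/d)_+^{(d-3)/2}$ satisfies $\|\chi\|_{C^2}\le C$. Differentiating $k$ times in each of $\tau$ and $\tau'$, we find
\[
\E|G^{(k)}_h(\tau)|^2\le C\iint\frac{h(x)h(y)}{(1-z^2)^{k+1/2}}
\le C\iint h(x)h(y)\bigl(|x-y|^{-2k-1}+|x+y|^{-2k-1}\bigr).
\]
The term with $|x+y|$ is the $I_{2k+1}$-pairing of $h$ with its antipodal image. By Cauchy--Schwarz it is at most $I_{2k+1}(h)$.
\end{proof}

\subsection{The H\"older Deficit}

Since $\int F^{d/(d-1)}d\sigma=1$, we can write
\[
\delta=\int\vartheta(F)\,d\sigma,\qquad\vartheta(s):=\frac{d-1}d\,s^{\frac d{d-1}}-s+\frac1d .
\]
The inequality $s^{1/(d-1)}\ge1+\frac{\log s}{d-1}$ gives
\begin{equation}\label{eq:theta}
\vartheta(s)\ge\frac{s\log s-s+1}d\ge\frac cd\min\{|s-1|^2,|s-1|\}.
\end{equation}
Decompose
\[
f-1=h_1+h_2,\qquad h_1:=\min\{f,2\}-1,\qquad h_2:=(f-2)_+ .
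\]

\begin{lemma}\label{lem:deficit}
We have
\[
m\le4\delta,\qquad\|h_1\|_{L^2}^2+\|h_2\|_{L^1}\le C\min\{d\delta,1\},\qquad\Bigl|\int x\,f(x)\,d\sigma(x)\Bigr|^2\le\frac{C\delta}{\sqrt d}.
\]
\end{lemma}

\begin{proof}
On $K\cap\{\rho>2\}$ we have $\vartheta(F)\ge\rho^d/4$. This gives the first bound.

Wherever $f\ne F$, we have $f=0$ and $F\ge2$. Hence $h_1^2+h_2\le2\min\{|F-1|^2,|F-1|\}$ everywhere. Together with \eqref{eq:theta}, $|h_1|\le1$ and $\int h_2\,d\sigma\le1$, this gives the second bound.

For the third, we use the identity
\[
\frac{d-1}d\bigl(F^{\frac d{d-1}}-F\bigr)=\vartheta(F)+\frac{F-1}d .
\]
By \eqref{eq:theta}, $\|F-1\|_{L^1}\le C(d\delta+\sqrt{d\delta})$. Also $\|F-f\|_{L^1}\le m$. The balancing condition \eqref{eq:normal} therefore yields
\[
\Bigl|\int x\,f\,d\sigma\Bigr|\le\bigl\|F^{\frac d{d-1}}-f\bigr\|_{L^1}\le C\bigl(\delta+\sqrt{\delta/d}\bigr).
\]
By \eqref{eq:moments} with $k=1$, the left side is also at most $C/\sqrt d$. We conclude by noting that $\min\{\delta^2,1/d\}\le\delta/\sqrt d$.
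\end{proof}

\subsection{The Low Part}

Decompose $f$ into spherical harmonics as
\[
f=\bar f+Y_1+Y_2+Y_{\ge3},
\]
where $\bar f=\int f\,d\sigma$, the component $Y_l$ has degree $l$, and $Y_{\ge3}$ is the remainder. By the Funk--Hecke formula,
\begin{equation}\label{eq:decomp}
G_f=\bar f\,G_1+b\,Q+R,
\end{equation}
where
\[
b:=\frac{Y_2(u)}d,\qquad Q(\tau):=\Bigl(\frac{d+1}d\tau^2-1\Bigr)G_1(\tau),\qquad R(\tau):=\frac{Y_1(u)}{\sqrt d}\,\tau G_1(\tau)+G_{Y_{\ge3}}(\tau).
\]
Put $\beta:=\|R\|_\infty+\|R'\|_\infty$. Both $b$ and $\beta$ are functions of $u$.

\begin{lemma}\label{lem:low}
We have $\E\beta^2\le C\delta/\sqrt d$ and $\E\,b^4\le C\delta/d$.
\end{lemma}

\begin{proof}
\textbf{Step 1. A kernel estimate.} For a function $\kappa$ on $[-1,1)$, write
\[
\kappa[h]:=\iint\kappa(x\cdot y)h(x)h(y)\,d\sigma(x)\,d\sigma(y).
\]
Suppose that this form is positive semidefinite, and that $|\kappa(z)|\le C|z|^k(1-z)^{-5/2}$ with $k\in\{2,3\}$.

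The density of $x\cdot y$ under $\sigma$ is $\gamma_d(1-z^2)^{(d-2)/2}$, so \eqref{eq:moments} also holds with $1$ in place of $f$. Schur's test then gives $\kappa[h_1]\le Cd^{-k/2}\|h_1\|_{L^2}^2$. Since $0\le h_2\le f$, Lemma \ref{lem:moments} gives $\kappa[h_2]\le Cd^{-k/2}\|h_2\|_{L^1}$. The form is diagonal in spherical harmonics. Thus, by Lemma \ref{lem:deficit},
\begin{equation}\label{eq:kernel}
\kappa[Y_2]+\kappa[Y_{\ge3}]\le\kappa[f-1]\le2\kappa[h_1]+2\kappa[h_2]\le Cd^{-k/2}\min\{d\delta,1\}.
\end{equation}

\medskip\noindent
\textbf{Step 2. Degrees at least three.} Let $a\in\{1,3,5\}$. Let $\kappa_a(z)$ be $(2-2z)^{-a/2}$ minus its Taylor polynomial of degree two at $z=0$. Then $|\kappa_a(z)|\le C|z|^3(1-z)^{-5/2}$. The Taylor coefficients of $\kappa_a$ are nonnegative. Hence $\kappa_a(r\,x\cdot y)$ is a positive semidefinite kernel for $0<r<1$, and by dominated convergence also for $r=1$.

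The function $Y_{\ge3}$ is orthogonal to all polynomials of degree at most two. So \eqref{eq:kernel} with $k=3$ gives
\[
I_a(Y_{\ge3})=\kappa_a[Y_{\ge3}]\le C\delta/\sqrt d .
\]
By Lemma \ref{lem:G} and the embedding $H^2(\R)\subset C^1(\R)$, we obtain $\E\|G_{Y_{\ge3}}\|_{C^1}^2\le C\delta/\sqrt d$.

\medskip\noindent
\textbf{Step 3. Degree one.} We have $Y_1(u)=(d+1)\,u\cdot\int xf\,d\sigma$. Lemma \ref{lem:deficit} gives
\[
\E\,\frac{Y_1(u)^2}{d}=\frac{d+1}d\Bigl|\int xf\,d\sigma\Bigr|^2\le\frac{C\delta}{\sqrt d}.
\]
Together with Step 2, this proves the bound for $\beta$.

\medskip\noindent
\textbf{Step 4. Degree two.} The kernel $(x\cdot y)^2$ is positive semidefinite. It acts on harmonics of degree two with eigenvalue $2/((d+1)(d+3))$. So \eqref{eq:kernel} with $k=2$ gives
\[
\E\,b^2\le C\min\{\delta,1/d\}.
\]
A quadratic form in a standard Gaussian vector has $L^4$ norm at most three times its $L^2$ norm. By polar coordinates and Jensen's inequality, the same holds on the sphere. Hence $\E\,b^4\le81(\E\,b^2)^2\le C\delta/d$.
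\end{proof}

\subsection{The High Part}

Put $H:=\sum_{j\ge J}G_{f_j}\ge0$. This function may have narrow peaks. The next lemma says that they rarely occur close to $\tau=0$.

\begin{lemma}\label{lem:H}
For every $\tau_0>0$,
\[
\E\|H\|_\infty^2\le Cd^{-1/2}m^{9/5},\qquad\E\sup_{|\tau|\le\tau_0}|H(\tau)-H(0)|\le C\tau_0^{1/2}d^{-1/4}m^{9/10}.
\]
\end{lemma}

\begin{proof}
Fix $j\ge J$ and write $G=G_{f_j}$. Since $\|G\|_\infty^2\le\|G\|_{L^2}\|G'\|_{L^2}$, Lemmas \ref{lem:G} and \ref{lem:high} give $\E\|G\|^2_\infty\le C\varepsilon_j^2$. They also give, for every $\tau$,
\[
\E\,G(\tau)^2\le C2^{-j}\varepsilon_j^2,\qquad\E\,G'(\tau)^2\le C2^j\varepsilon_j^2 .
\]
If $\tau_0\le2^{-j}$, then
\[
\E\sup_{|\tau|\le\tau_0}|G(\tau)-G(0)|\le\int_{-\tau_0}^{\tau_0}\E|G'|\le C\tau_02^{j/2}\varepsilon_j\le C\tau_0^{1/2}\varepsilon_j .
\]
If $\tau_0>2^{-j}$, then
\[
\E\sup_{|\tau|\le\tau_0}G(\tau)^2\le\E\,G(0)^2+2\int_{-\tau_0}^{\tau_0}\E|GG'|\le C(2^{-j}+\tau_0)\varepsilon_j^2\le C\tau_0\varepsilon_j^2,
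\]
and the bound $C\tau_0^{1/2}\varepsilon_j$ holds again. Now sum over $j$, using Minkowski's inequality and Lemma \ref{lem:high}.
\end{proof}

\subsection{The Sharp Inequality}

\begin{proof}[Proof of \eqref{eq:main}]
Suppose first that $\bar f<\frac14$. By \eqref{eq:MG}, \eqref{eq:decomp} and Lemmas \ref{lem:low} and \ref{lem:H},
\[
\cM(F)\le\tfrac14+C\,\E|b|+\E\beta+\E\|H\|_\infty\le\tfrac14+Cd^{-1/4}\le\tfrac12\le1-\tfrac\delta2 .
\]

Now suppose that $\bar f\ge\frac14$. Put $\theta=\min\{|\tau|,1\}$. Since $Q$ is even and $\|Q\|_{C^2}\le C$, we have
\[
G_1(\tau)\le1-c\theta^2,\qquad|Q(\tau)-Q(0)|\le C\theta^2,\qquad|R(\tau)-R(0)|\le2\beta\theta .
\]
By \eqref{eq:decomp} and Young's inequality, there is an absolute constant $c_1>0$ such that
\begin{equation}\label{eq:concave}
G_f(\tau)-G_f(0)\le-\frac c4\theta^2+C|b|\theta^2+2\beta\theta\le-c_1\theta^2+C(b^4+\beta^2).
\end{equation}

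We use the term $-c_1\theta^2$ to absorb the peaks of $H$. If $m=0$, then $H=0$. Otherwise put $\tau_0=m^{1/3}\le1$. For $|\tau|\ge\tau_0$,
\[
H(\tau)-c_1\theta^2\le\|H\|_\infty-c_1\tau_0^2\le\frac{\|H\|_\infty^2}{4c_1\tau_0^2}.
\]
Since $H(0)\ge0$, Lemma \ref{lem:H} yields
\begin{equation}\label{eq:peaks}
\begin{aligned}
\E\sup_\tau\bigl(H(\tau)-H(0)-c_1\theta^2\bigr)
&\le\E\sup_{|\tau|\le\tau_0}|H(\tau)-H(0)|+\frac{\E\|H\|_\infty^2}{4c_1\tau_0^2}\\
&\le Cd^{-1/4}m^{16/15}+Cd^{-1/2}m^{17/15}\le Cd^{-1/4}\delta .
\end{aligned}
\end{equation}
In the last step we used $m\le\min\{1,4\delta\}$.

Recall that $G_F=G_f+H$. Adding \eqref{eq:concave} and \eqref{eq:peaks}, and applying Lemmas \ref{lem:G} and \ref{lem:low}, we obtain
\[
\cM(F)\le\E\,G_F(0)+Cd^{-1/4}\delta=1-\delta+Cd^{-1/4}\delta\le1-\frac\delta2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Aprecise}]
Let $\Theta=\gamma_d|S^d|^{1/d}=|S^{d-1}|/|S^d|^{1-1/d}$. By \eqref{eq:WM} and \eqref{eq:main}, every tight set satisfies \eqref{eq:goal}. Proposition \ref{prop:reduction} extends this to all compact sets.

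Suppose that $|K|>0$ and that equality holds. Then $K$ is tight by Proposition \ref{prop:reduction}. After the normalization \eqref{eq:normal}, the inequalities \eqref{eq:WM} and \eqref{eq:main} force $\delta=0$. By \eqref{eq:theta}, $F=1$ almost everywhere on $S^d$. The compact set $\Phi(K)$ thus has full measure, so it is all of $S^d$, and $\rho\equiv1$. Hence $K=N$ and $g$ is round.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

We return to a general conformal immersion. Theorem \ref{thm:B} follows from the next statement by taking $K=N$ and passing to the infimum over $\Phi$.

\begin{theorem}\label{thm:Bprecise}
Let $d\ge d_0$, let $\Phi:(N^d,g)\to S^q$ be a conformal immersion, and let $\cV$ satisfy \eqref{eq:V}. Then every compact set $K\subset N$ satisfies
\[
W(K)\le\bigl(1+Cd^{-1/4}\bigr)\gamma_d\,\cV^{1/d}|K|^{1-1/d}.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:reduction} and \eqref{eq:WM}, it is enough to prove $\cM(F)\le1+Cd^{-1/4}$ for a tight set normalized by \eqref{eq:normal}. We use the splitting of Section \ref{sec:split}.

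For the high part, Lemmas \ref{lem:fourier} and \ref{lem:high} give
\[
\sum_{j\ge J}\cM(f_j)\le C\sum_{j\ge J}\varepsilon_j\le Cd^{-1/4}.
\]

For the low part, put $z=x\cdot y$. Since $\int f\,d\sigma\le1$, we have $\Psi_f(s)\le e^{-s^2}+r(s)$, where
\[
r(s):=\iint f(x)f(y)\Bigl(\bigl|e^{-s^2(1-z)}-e^{-s^2}\bigr|+Cd^{-1/2}e^{-s^2(1-z)/2}\Bigr)d\sigma(x)\,d\sigma(y).
\]
For fixed $z$, the difference inside the absolute value has a fixed sign. Evaluating the Gaussian integrals and using Lemma \ref{lem:moments}, we find
\[
\int_\R(1+s^2)r(s)\,ds\le C\iint f(x)f(y)\,\frac{|z|+d^{-1/2}}{(1-z)^{3/2}}\,d\sigma(x)\,d\sigma(y)\le Cd^{-1/2}.
\]
By Cauchy--Schwarz, $\int r^{1/2}\le Cd^{-1/4}$. Therefore
\[
\int_\R\Psi_f^{1/2}\le\int_\R e^{-s^2/2}ds+\int_\R r^{1/2}\le\sqrt{2\pi}+Cd^{-1/4}.
\]
Lemma \ref{lem:fourier} now gives $\cM(f)\le1+Cd^{-1/4}$, and the subadditivity of $\cM$ completes the proof.
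\end{proof}

\section{Optimality and Applications to Min--Max Theory}\label{sec:app}

\subsection{Optimality for Manifolds with Boundary}

\begin{corollary}\label{cor:sup}
Let $(N^d,g)$ be as in Theorem \ref{thm:A}. Then
\[
\sup_{g'\in[g]}\frac{\omega_1(N,g')}{\Vol(N,g')^{1-1/d}}=\frac{|S^{d-1}|}{|S^d|^{1-1/d}},
\]
and the supremum is attained if and only if $\partial N=\emptyset$.
\end{corollary}

\begin{proof}
If $\partial N=\emptyset$, the embedding is onto, so $[g]$ contains a round metric. Suppose that $\partial N\ne\emptyset$. By Theorem \ref{thm:A}, only the lower bound for the supremum remains to be proved.

Composing the embedding with M\"obius dilations about an interior point, we obtain domains $N_i\subset S^d$, conformal to $N$, with $|S^d\setminus N_i|\to0$ and $\cH^{d-1}(\partial N_i)\to0$. Every one-sweepout of $N_i$ has a slice bounding a set of volume $|N_i|/2$. By the spherical isoperimetric inequality, this set has perimeter at least $|S^{d-1}|-o(1)$ in $S^d$. The part of its boundary lying in $\partial N_i$ has area $o(1)$. Hence $\omega_1(N_i)\ge|S^{d-1}|-o(1)$.
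\end{proof}

\subsection{A Local Statement in Lower Dimensions}

\begin{proposition}\label{prop:local}
For every $d\ge4$, inequality \eqref{eq:hersch} holds for $g=\rho^2g_{S^d}$ whenever $\rho$ is sufficiently close to $1$ in $C^2(S^d)$. For such $\rho$, equality holds only if $g$ is round.
\end{proposition}

\begin{proof}
Put $F=\rho^{d-1}$. By the inverse function theorem, after a M\"obius transformation close to the identity and a rescaling, we may assume $\int xF\,d\sigma=0$ and $\int\rho^d\,d\sigma=1$. Let $a_u(t)$ be the $g$-area of $\{x\cdot u=t\}$ divided by $|S^{d-1}|$. For $\rho\equiv1$ it equals $(1-t^2)^{(d-1)/2}$.

Fix a small $\varepsilon>0$. If $\rho$ is close enough to $1$, then $a_u$ attains its maximum in a fixed interval about $0$ on which $a_u''\le-(1-\varepsilon)(d-1)$. Thus
\[
\max_ta_u(t)\le a_u(0)+\frac{a_u'(0)^2}{2(1-\varepsilon)(d-1)} .
\]
Let $F_l$ be the harmonic components of $F$, and let $P_l$ be the Gegenbauer polynomials of $S^d$ with $P_l(1)=1$. The Funk--Hecke formula gives $a_u'(0)=\sum_lP_l'(0)F_l(u)$. The multipliers vanish for even $l$. For odd $l$ they satisfy
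\[
P_1'(0)=1,\qquad|P'_{l+2}(0)|=\frac{l+2}{l+d-1}\,|P'_l(0)| .
\]
Since $F_1=0$, it follows that $\E\,a_u'(0)^2\le9d^{-2}\|F-1\|_{L^2}^2$. On the other hand, $\vartheta''(1)=1/(d-1)$, so
\[
\E\,a_u(0)=1-\int\vartheta(F)\,d\sigma\le1-\frac{1-\varepsilon}{2(d-1)}\|F-1\|_{L^2}^2 .
\]
Because $9d^{-2}<(1-\varepsilon)^2$, we get $\E\max_ta_u(t)<1$ unless $F\equiv1$.
\end{proof}

\subsection{Minimal Hypersurfaces and the Volume Spectrum}

We use the following form of the min--max theorem. A compact connected Riemannian manifold $N^d$ with $d\ge3$ contains a nonempty free-boundary minimal hypersurface of area at most $W(N)$, smoothly embedded outside a closed set of Hausdorff dimension at most $d-8$. Its boundary may be empty, and its interior may touch $\partial N$. For closed $N$ this is the theorem of Almgren, Pitts \cite{Pit} and Schoen--Simon \cite{SS}. With boundary it is the min--max theorem of Li and Zhou \cite{LZ}, extended to all dimensions by Bellettini, Li, Parise and Sarnataro \cite{BLPS}.

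\begin{theorem}\label{thm:existence}
Every compact connected $(N^d,g)$ with $d\ge d_0$ contains such a minimal hypersurface $\Sigma$ with
\[
\cH^{d-1}(\Sigma)\le\bigl(1+Cd^{-1/4}\bigr)\sqrt{\frac d{2\pi}}\;V_c(N,[g])^{1/d}\,\Vol(N,g)^{1-1/d}.
\]
If $N$ embeds conformally in $S^d$, then $\Sigma$ can be chosen with
\[
\cH^{d-1}(\Sigma)\le|S^{d-1}|\left(\frac{\Vol(N,g)}{|S^d|}\right)^{1-1/d},
\]
and this inequality is strict unless $(N,g)$ is a round sphere.
\end{theorem}

\begin{proof}
Combine the min--max theorem with Theorems \ref{thm:Bprecise} and \ref{thm:Aprecise} for $K=N$.
\end{proof}

Finally, the Weyl law of \cite{LMN} states that there is a constant $a_d>0$ such that
\[
\lim_{k\to\infty}k^{-1/d}\,\omega_k(N,g)=a_d\Vol(N,g)^{1-1/d}
\]
for every compact $(N^d,g)$, with or without boundary.

\begin{theorem}\label{thm:rigidity}
Let $(N^d,g)$ be as in Theorem \ref{thm:A}. If $\omega_k(N,g)=\omega_k(S^d)$ for all $k\ge1$, then $(N,g)$ is isometric to the unit sphere. This applies in particular to every closed, simply connected, locally conformally flat manifold of dimension $d\ge d_0$.
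\end{theorem}

\begin{proof}
The Weyl law gives $\Vol(N,g)=|S^d|$. Since also $\omega_1(N,g)=|S^{d-1}|$, equality holds in \eqref{eq:hersch}. So $(N,g)$ is a round sphere of radius one. The last assertion follows from Kuiper's theorem \cite{Kui} that such a manifold is conformally diffeomorphic to $S^d$.
\end{proof}

\end{document}
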